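\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\codim}{\operatorname{codim}}

\title{The Manin--Peyre Conjecture for Linear Sections of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and adelic equidistribution, for every smooth linear section of codimension $R$ of the Grassmannian $\Gr(k,n)$ over $\Q$ with $n\geq k(R+2)-2$. The proof rests on a Hardy--Littlewood formula for the underlying multilinear system, which we obtain from the geometry of numbers by moving one vector at a time.
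\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Result}

Let $\Gr(k,n)$ be the Grassmannian of $k$-planes in $\Q^n$, in its Pl\"ucker embedding. Let $\omega_1,\dots,\omega_R$ be alternating $k$-linear forms on $\Z^n$. They define the linear section
$$X:=\{L\in\Gr(k,n):\ \omega_1|_L=\dots=\omega_R|_L=0\}.$$
We call $X$ a \emph{smooth section of codimension $R$} if these $R$ hyperplanes cut $\Gr(k,n)$ transversally. Fix a norm $\|\cdot\|$ on $\bigwedge^k\R^n$. The height of $L\in X(\Q)$ is $H(L):=\|x_1\wedge\dots\wedge x_k\|$, where $x_1,\dots,x_k$ is a basis of $L\cap\Z^n$.

If $\dim X\geq3$, then by the Lefschetz theorem $X$ is geometrically irreducible and its geometric Picard group is generated by $\mathcal O(1)$. The anticanonical bundle is $\mathcal O(n-R)$. For $R<n$, the conjecture of Manin \cite{FMT89, BM90} predicts that a suitable dense open subset of $X$ has asymptotically $cB^{n-R}$ rational points of height at most $B$. According to Peyre \cite{Pe95}, the number $(n-R)c$ should be the volume of the closure of $X(\Q)$ in $X(\A)$ for a Tamagawa measure $\tau$, which we recall in \S\ref{Measures}. The closest earlier results are the following.
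\begin{itemize}
\item[(1)] The Grassmannian itself was treated by Schmidt \cite{Sc68}. General flag varieties were treated by Franke, Manin and Tschinkel \cite{FMT89}, and their constant was identified by Peyre \cite{Pe95}. This covers $k=2$, $R=1$ and $n$ even.
\item[(2)] A section which is an equivariant compactification of a vector group falls under the theorem of Chambert-Loir and Tschinkel \cite{CT02}. The split quintic del Pezzo surface, a section of $\Gr(2,5)$, was treated by de la Bret\`eche \cite{Br02} through its universal torsor.
\item[(3)] The circle method counts the tuples $(x_1,\dots,x_k)$ in a box at which all the $\omega_j$ vanish. Birch's theorem \cite{Bi62} requires a singular locus of codimension greater than $R(R+1)(k-1)2^{k-1}$; see Diao and Wurzinger \cite{DW26} for a recent refinement of Birch's bound. Conditions linear in $R$ were obtained by Rydin Myerson \cite{RM18} for quadratic systems, and by Hochfilzer \cite{Ho23} for bilinear ones. In products of projective spaces the method has given cases of Manin's conjecture, see Schindler \cite{Sc16} and Blomer--Br\"udern \cite{BB18}.
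\end{itemize}
The results in (1) and (2) concern special varieties, while the sections $X$ depend on $R(\binom nk-R)$ parameters. The results in (3) do not order the planes by height, since a reduced basis of $L\cap\Z^n$ may have any shape. The unbalanced shapes do matter: they can carry as many points as the main term (Proposition \ref{Accum}). To our knowledge, the conjecture has been open for a general section with $R\geq3$, however large $n$ is. We prove:

\begin{theorem}\label{MainThm}
Let $k\geq2$, $R\geq1$ and
\begin{equation}\label{Range}
n\geq k(R+2)-2.
\end{equation}
Let $X\subset\Gr(k,n)$ be a smooth section of codimension $R$ over $\Q$. There is a closed subset $Z\subsetneq X$ such that, for every non-empty Zariski open $U\subset X\setminus Z$ and every continuous $\varphi:X(\A)\to\C$,
$$\lim_{B\to\infty}\frac1{B^{n-R}}\sum_{\substack{L\in U(\Q)\\ H(L)\leq B}}\varphi(L)=\frac1{n-R}\int_{X(\A)}\varphi\,d\tau.$$
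\end{theorem}

\begin{remark}
The theorem shows that $X(\Q)$ is dense in $X(\A)$. Hence the case $\varphi=1$ is Manin's conjecture with Peyre's constant.
\end{remark}

\begin{remark}
We do not reach the whole Fano range $R<n$, and we give no error term. The Hardy--Littlewood formula behind the theorem is false for $n\leq kR$ (see \S\ref{Limit}), so the coefficient of $R$ in (\ref{Range}) is the best possible for that formula.
\end{remark}

\noindent For Grassmannians of lines the exceptional set is explicit.

\begin{corollary}
Let $X\subset\Gr(2,n)$ be a smooth section of codimension $1\leq R\leq n/2-1$. Let $U$ consist of the $L\in X$ which have zero intersection with the kernel of every non-trivial complex linear combination of $\omega_1,\dots,\omega_R$. Then
$$\#\{L\in U(\Q):H(L)\leq B\}\sim\frac{\tau(X(\A))}{n-R}\,B^{n-R}.$$
\end{corollary}
\begin{proof}
By Remark \ref{ZforLines}, Theorem \ref{MainThm} applies to this $U$.
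\end{proof}

\subsection{Geometric Intuition of the Method}

Take $k=2$ and put $r=n-R$. Let $N(P)$ count the pairs of integral vectors $x,y$ of length at most $P$ with $\omega_j(x,y)=0$ for all $j$. We expect $N(P)\asymp P^{2r}$.

For $x$ outside a subvariety $D$, the possible $y$ form a lattice of rank $r$. Dividing the range of $y$ by $T$ therefore divides the count by at most $(5T)^r$. Doing the same with $x$, we get
$$N(P)\leq(5T)^{2r}N(P/T)+O_T(P^{n+1}),$$
where the last term comes from $D$. If $n+1<2r$, iteration with a large fixed $T$ gives $N(P)\ll_\epsilon P^{2r+\epsilon}$.

This bound improves itself. A lattice with no basis much shorter than $P$ loses fewer points than expected when the range shrinks. If such lattices carried many solutions, a slightly smaller box would violate the upper bound. So for almost all solutions, $y$ is equidistributed in its lattice when $x$ is fixed, and conversely.

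It remains to sum the reciprocal of the determinant of the lattice over $x$. The dangerous $x$ are those close to $D$ at some place, possibly at a very large prime. We do not estimate their determinants. We count the solutions lying above them by fixing $y$ and sieving $x$ in its own lattice.

Counting subspaces by summing over a last basis vector goes back to Schmidt \cite{Sc68}. The sieve is that of Ekedahl \cite{Ek91} and Poonen \cite{Po03}. It was used inside a family of lattices, in order to sieve the points of a quadric, by Browning and Heath-Brown \cite{BH21}.

\subsection{Organization of the Paper}

In \S2 we fix the notations, construct $Z$ and describe the measures. We then reduce Theorem \ref{MainThm} to two counting statements in \S\ref{Reduction}. In \S3 we prove the estimates which take place inside a single lattice. In \S4 we sum them over the lattices and prove the two statements. In \S5 we explain the need for $Z$ and for a condition such as (\ref{Range}).

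\section{Preliminaries and First Reductions}

\subsection{Notations and Conventions}

Until the end of \S4 we assume the hypotheses of Theorem \ref{MainThm}. We put
$$r:=n-R,\qquad \delta:=\frac1{5kr}.$$
By (\ref{Range}) we have $r\geq3k-3\geq k+1$. The Euclidean norm is $|\cdot|$. Implied constants may depend on the forms $\omega_j$, on the norm $\|\cdot\|$, and on any fixed variety or test function under discussion.

\subsubsection{Geometry of Numbers}

Let $\Lambda\subset\R^n$ be a lattice of rank $m$, with successive minima $\lambda_1\leq\dots\leq\lambda_m$. Write $\Lambda(P):=\{y\in\Lambda:|y|\leq P\}$. By Minkowski's theory \cite{Ca59}, $\Lambda$ has a \emph{reduced basis} $v_1,\dots,v_m$, and with constants depending only on $n$ we have
\begin{equation}\label{Mink}
\Big|\sum_jt_jv_j\Big|\asymp\sum_j|t_j|\lambda_j\quad(t\in\R^m),\qquad \det\Lambda\asymp\prod_j\lambda_j,\qquad \#\Lambda(P)\asymp\prod_j\Big(1+\frac P{\lambda_j}\Big).
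\end{equation}
For $\Lambda$ of rank $r$ we define
$$E_P(\Lambda):=\prod_{j=1}^{r-1}\Big(1+\frac P{\lambda_j}\Big).$$

\begin{lemma}\label{Lattice}
Let $\Lambda$ have rank $r$, and let $P>0$, $T\geq1$.
\begin{itemize}
\item[(1)] $\#\Lambda(P)\leq(5T)^r\,\#\Lambda(P/T)$.
\item[(2)] $E_P(\Lambda)\ll T^{r-1}\,\#\Lambda(P/T)$ and $\#\Lambda(P)\ll P^r/\det\Lambda+E_P(\Lambda)$.
\item[(3)] Let $w$ be a Lipschitz function supported in the unit ball, $q\geq1$ an integer and $y_0\in\Lambda$. Then
$$\sum_{y\in y_0+q\Lambda}w(y/P)=\frac{P^r}{q^r\det\Lambda}\int_{\Lambda\otimes\R}w+O(E_P(\Lambda)),$$
with a constant depending only on $n$, $q$ and the Lipschitz constant of $w$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The ball of radius $P$ in $\Lambda\otimes\R$ is covered by at most $(1+4T)^r$ balls of radius $P/2T$. Taking differences shows that each of these contains at most $\#\Lambda(P/T)$ points of $\Lambda$.

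(2) Both bounds follow from (\ref{Mink}). For the second, separate the cases $\lambda_r\leq P$ and $\lambda_r>P$.

(3) If $\lambda_r>P$, both the sum and the main term are $O(E_P(\Lambda))$. Otherwise we compare the sum with the integral on cells of diameter $O(q\lambda_r/P)$. The error is $\ll(\lambda_r/P)P^r/\det\Lambda\ll E_P(\Lambda)$.
\end{proof}

\begin{definition}
A lattice is \emph{round} (at the scale $P$) if it is a primitive sublattice of $\Z^n$ of rank $r$ with $\lambda_r\leq P^{1-\delta}$.
\end{definition}

\subsubsection{Multicones}

A \emph{multicone} in $\Aff^{ln}=(\Aff^n_\Z)^l$ is a closed subset $V$ cut out by finitely many integral polynomials, each homogeneous in each of the $l$ vector variables. We fix such equations for every multicone that occurs. By $\codim V$ we mean the codimension of $V_\C$, which is $+\infty$ if $V_\C$ is empty. We allow $l=0$, in which case the equations are integers.

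Let $l\geq1$. For a point $z$ of $\Aff^{(l-1)n}$ over any field, the fibre $V_z=\{y:(z,y)\in V\}$ is empty or a cone. For $0\leq a\leq n$ put
$$V^{(a)}:=\{z\in\Aff^{(l-1)n}:\ V_z\neq\emptyset,\ \dim V_z\geq n-a\}.$$
The dimension of a cone is its local dimension at the origin. Hence $V^{(a)}$ is closed, by Chevalley's theorem on the upper semicontinuity of the local fibre dimension. It is stable under scaling each variable, so it is a multicone. Comparing dimensions gives
\begin{equation}\label{Jump}
\codim V^{(a)}\geq\codim V-a.
\end{equation}

We shall often use the \emph{trivial bounds}. A subvariety of $\Aff^m_\C$ of dimension $d$ has $O(P^d)$ integral points of length at most $P$, for $P\geq1$. A subvariety of $\Aff^m_{\F_p}$ of dimension $d$ has $O(p^d)$ points over $\F_p$. The constants depend only on $m$ and on a bound for the degrees of the equations.

\subsubsection{The Multilinear System}

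We regard $x=(x_1,\dots,x_k)$ as an $n\times k$ matrix, on which $\GL_k$ acts from the right. We write $\wedge x:=x_1\wedge\dots\wedge x_k$, we write $\langle x\rangle$ for the span, and $\hat x_i$ for the $(k-1)$-tuple obtained by deleting $x_i$. Put $\omega:=(\omega_1,\dots,\omega_R)$ and
$$Y:=\{x\in\Aff^{kn}:\omega(x)=0\},\qquad Y^\circ:=\{x\in Y_\Q:\wedge x\neq0\}.$$
Then $Y^\circ\to X$ is a Zariski locally trivial $\GL_k$-torsor. Transversality means that $d\omega_1,\dots,d\omega_R$ are linearly independent at every point of $Y^\circ(\C)$. We set
$$\mathcal S(P):=\{x\in Y(\Z):|x_1|,\dots,|x_k|\leq P\},\qquad N(P):=\#\mathcal S(P).$$

For a $(k-1)$-tuple $z$, let $J(z)$ be the $R\times n$ matrix with $J(z)y=\omega(z,y)$. Let $D\subset\Aff^{(k-1)n}$ be the multicone whose equations are the $R\times R$ minors of $J$, and let
$$\Sigma_i:=\{x\in Y:\hat x_i\in D\}.$$
For integral $z\notin D(\Q)$, the lattice $\Lambda_z:=\ker J(z)\cap\Z^n$ is primitive of rank $r$. Since $\omega$ is alternating, an integral tuple $x$ with $\hat x_i=z$ lies in $Y$ exactly when $x_i\in\Lambda_z$.

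\subsection{Degenerate Locus and Exceptional Set}

\begin{lemma}\label{Dim}
We have $\codim D>(k-1)(R+1)$ and $\codim\Sigma_i\geq kR+1$.
\end{lemma}
\begin{proof}
Put $c:=n-k+1$ and $\omega_\beta:=\sum_j\beta_j\omega_j$. Consider
$$I:=\{(\beta,z)\in(\C^R\setminus\{0\})\times\C^{(k-1)n}:\ \omega_\beta(z,\cdot)=0\}.$$
We claim that $I$ has codimension at least $c$. The linearly dependent $z$ have codimension $c+1$, so it suffices to work at a point $(\beta,z)\in I$ with $z$ independent.

Suppose that $y\in\C^n$ annihilates the image of the differential of $(\beta,z)\mapsto\omega_\beta(z,\cdot)$ at this point. Varying $\beta$ gives $\omega(z,y)=0$. Varying $z$ shows that the derivatives of $\omega_\beta$ at $(z,y)$ in the first $k-1$ vectors vanish. The derivative in the last vector is $\omega_\beta(z,\cdot)=0$. By transversality $(z,y)\notin Y^\circ(\C)$, so $y\in\langle z\rangle$. Thus the differential has rank at least $c$, which proves the claim.

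Let $D_e$ be the locus where $J$ has rank $R-e$, with $e\geq1$. The fibres of $I$ over $D_e$ have dimension $e$, so
$$\dim D_e\leq(k-1)n+R-c-e.$$
Hence $\codim D\geq c-R+1$. The fibres of $\Sigma_i$ over $D_e$ have dimension $n-R+e$, so $\codim\Sigma_i\geq c$. Finally, (\ref{Range}) says that $c\geq kR+k-1$, and both assertions follow.
\end{proof}

Given $1\leq i\leq k$ and $\mathbf a=(a_1,\dots,a_k)\in\{0,\dots,n\}^k$, we define multicones $V_l=V_l(i,\mathbf a)\subset\Aff^{ln}$ by
$$V_k:=\Sigma_i,\qquad V_{l-1}:=V_l^{(a_l)}\quad(1\leq l\leq k).$$
By (\ref{Jump}) and Lemma \ref{Dim},
\begin{equation}\label{Strata}
\codim V_l\geq kR+1-(a_{l+1}+\dots+a_k)\qquad(0\leq l\leq k).
\end{equation}
If $l<i$, then $\Sigma_i$ is stable under $\GL_l$ acting on the first $l$ vectors, and hence so is $V_l$.

\begin{definition}
For $1\leq l\leq k-1$, let $\mathcal B_l\subset\Aff^{ln}_\Q$ be the union of the generic fibres of those $V_l(i,\mathbf a)$ for which $i>l$ and
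$$\codim V_l(i,\mathbf a)>l(k-l)+R.$$
Let $Z$ be the set of $L\in X$ which, for some $l$, contain $l$ independent vectors forming a geometric point of $\mathcal B_l$.
\end{definition}

\begin{lemma}\label{ZProper}
The set $Z$ is closed and $Z\neq X$.
\end{lemma}
\begin{proof}
As $\mathcal B_l$ is $\GL_l$-stable, its independent tuples are the bases of the members of a closed subset of $\Gr(l,n)$ of codimension greater than $l(k-l)+R$. Pull this subset back to the variety of flags of type $(l,k)$ and project it to $\Gr(k,n)$. The projection is proper with fibres of dimension $l(k-l)$. So the image is closed of codimension greater than $R$, and cannot contain $X$.
\end{proof}

\begin{remark}\label{ZforLines}
For $k=2$ we have $\mathcal B_1\subset D$, and $D(\C)$ is the union of the kernels of the $\omega_\beta$ with $\beta\neq0$. Since $\codim D>R+1$, the same proof shows that the planes meeting $D\setminus\{0\}$ form a proper closed subset of $X$. It contains $Z$.
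\end{remark}

\subsection{Explicit Decomposition of Measures}\label{Measures}

We give $\R$ the Lebesgue measure, and $\Q_p$ the Haar measure for which $\Z_p$ has mass $1$. On $\bigwedge^k\Q_v^n$ we use the norm $\|\cdot\|_\infty=\|\cdot\|$ at $v=\infty$, and the maximum norm $\|\cdot\|_p$ at $v=p$.

The Leray form $\theta:=dx/(d\omega_1\wedge\dots\wedge d\omega_R)$ is a nowhere vanishing form of top degree on $Y^\circ$. Let $\mu_v$ be the measure $|\theta|_v$ on $Y^\circ(\Q_v)$, extended by zero to $Y(\Q_v)$. We need two decompositions of it.

\subsubsection{Over the Section}

Under $x\mapsto xg$ the form $\theta$ is multiplied by $(\det g)^r$. Let $s$ be a local section of $Y^\circ\to X$. The pull-back of $\theta$ under $(L,g)\mapsto s(L)g$ is then $(\det g)^{r-k}\,\theta_s\wedge dg$, where $dg$ is the standard volume form on $k\times k$ matrices and $\theta_s$ is a local generator of the canonical bundle $K_X$.

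Replacing $s$ by $s\gamma$ multiplies $\theta_s$ by $(\det\gamma)^r$. So $(\wedge s)^{\otimes r}\mapsto\theta_s$ is an isomorphism $\mathcal O(-r)\simeq K_X$. Through it the norms $\|\cdot\|_v$ metrize $K_X$, and the resulting anticanonical height is $H^r$. Peyre's measures are
$$\tau_v:=\frac{|\theta_s|_v}{\|\wedge s\|_v^r},\qquad \tau:=\tau_\infty\times\prod_p(1-p^{-1})\tau_p.$$
If for each $L\in X(\Q_v)$ we take any basis $s(L)$ with $\|\wedge s(L)\|_v=1$, then for measurable $F\geq0$
\begin{equation}\label{OverX}
\int F\,d\mu_v=\int_{X(\Q_v)}\int_{\GL_k(\Q_v)}F(s(L)g)\,|\det g|_v^{r-k}\,dg\,d\tau_v(L).
\end{equation}

We recall three classical formulas. The number $a(d)$ of sublattices of index $d$ in $\Z^k$ satisfies
$$\xi(u):=\sum_{d\geq1}a(d)d^{-u}=\zeta(u)\zeta(u-1)\cdots\zeta(u-k+1).$$
If $\xi_p$ denotes the Euler factor of $\xi$ at $p$, then
\begin{equation}\label{FinVol}
\int_{{\rm M}_k(\Z_p)}|\det g|_p^{r-k}\,dg=\xi_p(r)\prod_{j=1}^k(1-p^{-j}).
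\end{equation}
The part $|\det g|\leq t$ of $\GL_k(\R)/\GL_k(\Z)$ has Lebesgue volume $\zeta(2)\cdots\zeta(k)\,t^k/k$ (Minkowski, see \cite{Si45}). Therefore
\begin{equation}\label{InfVol}
\int_{\substack{\GL_k(\R)/\GL_k(\Z)\\|\det g|\leq1}}|\det g|^{r-k}\,dg=\frac{\zeta(2)\cdots\zeta(k)}r.
\end{equation}

\subsubsection{Over the First $k-1$ Vectors}

For $z\in\Q_v^{(k-1)n}\setminus D(\Q_v)$, let $\Delta_v(z)$ be the norm of the vector of $R\times R$ minors of $J(z)$. Here we take the Euclidean norm at $\infty$ and the maximum norm at $p$. Give $\ker J(z)$ the Euclidean measure at $\infty$, and at $p$ the Haar measure for which $\ker J(z)\cap\Z_p^n$ has mass $1$. The Leray measure of the linear system $J(z)y=0$ is $\Delta_v(z)^{-1}$ times this measure.

By Lemma \ref{Dim}, $\Sigma_k$ has smaller dimension than $Y^\circ$, so it is $\mu_v$-null. Also $\langle z\rangle$ is a proper subspace of $\ker J(z)$. Hence for $\Phi_v\geq0$
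\begin{equation}\label{OverZ}
\int\Phi_v\,d\mu_v=\int_{z\notin D(\Q_v)}I_v(z)\,dz,\qquad I_v(z):=\frac1{\Delta_v(z)}\int_{\ker J(z)}\Phi_v(z,y)\,dy.
\end{equation}
A primitive sublattice of $\Z^n$ and its orthogonal lattice have the same determinant. So for integral $z\notin D(\Q)$ we have
\begin{equation}\label{Det}
\det\Lambda_z=\prod_v\Delta_v(z).
\end{equation}

\subsection{Proof of Main Result: First Reduction}\label{Reduction}

We deduce the theorem from the next two propositions. The first is the Hardy--Littlewood formula for $Y$ in a cube.

\begin{proposition}\label{Cube}
\begin{itemize}
\item[(1)] We have $N(P)\ll P^{kr}$ for $P\geq1$.
\item[(2)] The product $\mu:=\prod_v\mu_v$ converges to a Radon measure on $\mathcal Y:=Y(\R)\times\prod_pY(\Z_p)$. For every $\Phi\in C_c(\mathcal Y)$,
$$\nu_P(\Phi):=P^{-kr}\sum_{x\in Y(\Z)}\Phi\big(x/P,(x)_p\big)\longrightarrow\int\Phi\,d\mu\qquad(P\to\infty).$$
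\end{itemize}
\end{proposition}
\begin{proof}
See \S\ref{MainTerm}.
\end{proof}

For a lattice $\Gamma\subset\Z^n$ of rank $k$, not necessarily primitive, put $H(\Gamma):=\|\wedge x\|$, where $x$ is any basis of $\Gamma$.

\begin{proposition}\label{Cusp}
Let $B>0$ and $K\geq1$. The number of lattices $\Gamma\subset\Z^n$ of rank $k$ with
$$\Gamma\otimes\Q\in X\setminus Z,\qquad H(\Gamma)\leq B,\qquad\lambda_k(\Gamma)\geq K\lambda_1(\Gamma)$$
is $O(K^{-1/4}B^r)$.
\end{proposition}
\begin{proof}
See \S\ref{CuspSec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
It suffices to treat $\varphi=\prod_{v\in S}\varphi_v$, with $S\ni\infty$ finite and each $\varphi_v\geq0$ continuous on $X(\Q_v)$. Indeed these functions include $1$ and span a dense subspace of $C(X(\A))$. Let $M^*(B)$ be the sum in the theorem. Let $M(B)$ be the sum of $\varphi(\Gamma\otimes\Q)$ over all lattices $\Gamma\subset\Z^n$ of rank $k$ with $\Gamma\otimes\Q\in U$ and $H(\Gamma)\leq B$.

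Fix $K\geq1$. The group $\GL_k(\Z)$ acts properly on the space of positive definite $k\times k$ matrices modulo scalars, and the shapes with $\lambda_k\leq K\lambda_1$ form a compact part of the quotient. Choose a continuous, compactly supported $\psi_0\geq0$ on this space whose periodization $\Psi_0$ is at least $1$ on that part. Put $\psi:=\psi_0/\max(1,\Psi_0)$, and regard it as a function of an independent tuple $x$ through its Gram matrix. The sum $\Psi(\Gamma)$ of $\psi$ over the bases of $\Gamma$ lies in $[0,1]$, and equals $1$ if $\lambda_k\leq K\lambda_1$.

Define a function on $\mathcal Y$ by
$$\Phi((x_v)_v):=\psi(x_\infty)\,\mathbf 1_{\|\wedge x_\infty\|\leq1}\,\mathbf 1_{\langle x_\infty\rangle\in U(\R)}\prod_{v\in S}\varphi_v(\langle x_v\rangle),$$
with the value $0$ if $\wedge x_v=0$ for some $v\in S$. With $P=B^{1/k}$, Proposition \ref{Cusp} gives
$$B^{-r}M(B)=\nu_P(\Phi)+O(K^{-1/4}).$$
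The function $\Phi$ is bounded and has compact support. It can be discontinuous only where $\wedge x_v=0$ for some $v\in S$, or $\|\wedge x_\infty\|=1$, or $\langle x_\infty\rangle\notin U(\R)$. These sets are $\mu$-null by (\ref{OverX}). Hence Proposition \ref{Cube} (2) still gives $\nu_P(\Phi)\to\int\Phi\,d\mu$.

We compute this integral by (\ref{OverX}). At $p$ we take for $s(L)$ a basis of $L\cap\Z_p^n$ and use (\ref{FinVol}). At $\infty$ we fold the integral onto $\GL_k(\R)/\GL_k(\Z)$, which replaces $\psi$ by $\Psi$. As $K\to\infty$ we have $\Psi\to1$ pointwise, so dominated convergence and (\ref{InfVol}) apply. The factors $\zeta(2)\cdots\zeta(k)$ cancel, and we obtain
$$\lim_{B\to\infty}B^{-r}M(B)=\frac{\xi(r)}r\int_{X(\A)}\varphi\,d\tau.$$

Sorting the lattices by their index in their saturation gives $M(B)=\sum_da(d)M^*(B/d)$. Thus $M^*(B)=\sum_db(d)M(B/d)$, where $\sum_db(d)d^{-u}=\xi(u)^{-1}$. Since $r\geq k+1$, the series $\sum_d|b(d)|d^{-r}$ converges. Moreover $M(B)\ll B^r$ for all $B>0$, by Proposition \ref{Cusp} with $K=1$. Dominated convergence now gives $B^{-r}M^*(B)\to r^{-1}\int\varphi\,d\tau$.
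\end{proof}

\section{Local Estimations}

In this section $V\subset\Aff^{ln}$ is a fixed multicone with equations $f_1,\dots,f_m$, where $l\geq1$. We put $V':=V^{(R+1)}$. Over any field,
\begin{equation}\label{SmallFibre}
z\notin V'\quad\Longrightarrow\quad\dim V_z\leq r-2.
\end{equation}
Let $\Lambda$ be a round lattice with reduced basis $v_1,\dots,v_r$. By (\ref{Mink}), the coordinate vectors of the points of $\Lambda(P)$ lie in a box
$$\mathcal T=\{t\in\Z^r:|t_j|\leq T_j\},\qquad P^\delta\leq T_j\ll P,\qquad\#\mathcal T\asymp\#\Lambda(P)\asymp P^r/\det\Lambda.$$
As $\Lambda$ is primitive, $v_1,\dots,v_r$ are independent modulo every prime.

\subsection{A Fixed Place}

\begin{lemma}\label{OnePlace}
Let $v$ be a place. Let $\mathcal K$ be a compact subset of $\R^{(l-1)n}$ if $v=\infty$, or of $\Z_p^{(l-1)n}$ if $v=p$, disjoint from $V'(\Q_v)$. For every $\epsilon>0$ there are $\eta>0$ and $P_0$ with the following property. If $P\geq P_0$, $z\in\mathcal K$ and $\Lambda$ is round, then
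$$\#\{y\in\Lambda(P):\max_j|f_j(z,y_v)|_v\leq\eta\}\leq\epsilon\,\#\Lambda(P),$$
where $y_\infty:=y/P$ and $y_p:=y$.
\end{lemma}
\begin{proof}
If $v=\infty$, let $\mathcal F$ be the set of real $n\times r$ matrices with orthonormal columns, and let $\Omega\subset\R^r$ be the ball of radius $2$. If $v=p$, let $\mathcal F$ be the set of $n\times r$ matrices over $\Z_p$ of rank $r$ modulo $p$, and let $\Omega=\Z_p^r$. On the compact set $\mathcal K\times\mathcal F$ put
$$m_\eta(z,e):={\rm vol}\{t\in\Omega:\max_j|f_j(z,et)|_v\leq\eta\}.$$
This function is upper semicontinuous, by Fatou's lemma. By (\ref{SmallFibre}), one of the polynomials $t\mapsto f_j(z,et)$ is non-zero. So $m_\eta$ decreases to $0$ pointwise as $\eta\to0$. By Dini's theorem, which needs only upper semicontinuity, $\sup m_\eta\to0$.

Let $v=p$ and $\eta=p^{-h}$. The condition on $y=\sum t_jv_j$ depends only on $t$ modulo $p^h$. Once $P^\delta\geq p^h$, it holds for at most $O(\sup m_\eta\cdot\#\mathcal T)$ points of $\mathcal T$, with a constant depending only on $r$.

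Let $v=\infty$. To each $y$ counted, attach the translate by $y/P$ of the half-open parallelepiped spanned by the $v_j/P$. These cells are disjoint, of volume $P^{-r}\det\Lambda$ and of diameter $O(P^{-\delta})$. For large $P$ they lie in the ball of radius $2$, and $\max_j|f_j(z,\cdot)|\leq2\eta$ on them. So their number is at most $\sup m_{2\eta}\cdot P^r/\det\Lambda$.

In both cases it remains to take $\eta$ small.
\end{proof}

\subsection{Large Primes}

The next lemma is a version of the Ekedahl--Poonen sieve for lopsided boxes, compare \cite{BH21}. We include the proof.

\begin{lemma}\label{Sieve}
Let $P,Q\geq2$ and let $\Lambda$ be round. Let $z\in\Z^{(l-1)n}$ consist of vectors of length at most $P$, and suppose that $z\bmod p\notin V'(\F_p)$ for all primes $p>Q$. Then
$$\#\{y\in\Lambda(P):\text{some prime }p>Q\text{ divides every }f_j(z,y)\}\ll(Q^{-1}+P^{-\delta})\,\#\Lambda(P).$$
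The constant is independent of $P$, $Q$, $z$ and $\Lambda$.
\end{lemma}
\begin{proof}
Put $F_j(t):=f_j(z,\sum_it_iv_i)$. These are integral forms of bounded degree with coefficients of size $P^{O(1)}$. By (\ref{SmallFibre}), their common zero locus in $\Aff^r_{\F_p}$ has dimension at most $r-2$ for each $p>Q$. The same holds over $\Q$, since the hypothesis forces $z\notin V'(\Q)$. Put $W:=\lfloor P^\delta\rfloor$. We bound the proportion of $t\in\mathcal T$ that are counted.

A prime $Q<p\leq W$ accounts for a proportion $O(p^{-2})$, by the trivial bound over $\F_p$. These primes contribute $O(1/Q)$ in total.

From now on consider only primes $p>\max(Q,W)$. We make two observations.
\begin{itemize}
\item[(a)] Each such prime accounts for a proportion $O(1/W)$. Indeed some $F_j$ is non-zero modulo $p$, so it has $O(W^{r-1})$ zeros modulo $p$ in any cube with $W$ integers on each side.
\item[(b)] A non-zero integer of size $P^{O(1)}$ is divisible by only $O(1)$ such primes.
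\end{itemize}
Let $F$ be one of the non-zero $F_j$. If $F$ is constant, we conclude by (a) and (b). Otherwise, no irreducible factor of $F$ in $\Q[t]$ divides all the $F_j$. So there are bounded integers $c_j$ such that $G:=\sum c_jF_j$ is coprime to $F$ in $\Q[t]$. Choose also a bounded $e\in\Z^r$ with $F(e)\neq0$. By (a) and (b), the primes dividing $F(e)$ contribute $O(1/W)$. Call $t\in\Z^r$ \emph{bad} if one of the remaining primes divides both $F(t)$ and $G(t)$.

The polynomials $F(t+se)$ and $G(t+se)$ are coprime in $\Q[t,s]$. The first has positive degree in $s$, with leading coefficient $F(e)$. Their resultant $\rho(t)$ with respect to $s$ is therefore non-zero, and it lies in the ideal they generate in $\Z[t,s]$. It has bounded degree and coefficients of size $P^{O(1)}$.

Let $\mathcal T'$ be the box $|t_j|\leq T_j+W|e|$, so that $\#\mathcal T'\ll\#\mathcal T$. We count the pairs $(t,s)\in\mathcal T'\times\{0,\dots,W-1\}$ for which $t+se$ is bad. There are $O(\#\mathcal T/W)$ points $t$ with $\rho(t)=0$, and they give $O(\#\mathcal T)$ pairs. For any other $t$, the prime in question divides $\rho(t)$, which leaves $O(1)$ primes by (b). For each of them, the congruence $F(t+se)\equiv0\pmod p$ has $O(1)$ solutions $s$, since $p\nmid F(e)$ and $p>W$.

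So there are $O(\#\mathcal T)$ pairs in all. Each bad point of $\mathcal T$ arises from $W$ pairs. Hence the bad points have proportion $O(1/W)$.
\end{proof}

\section{Global Estimations}

\subsection{Upper Bounds}

Let $\mathcal C\subset Y(\Z)$ be defined by conditions which do not involve the vector $x_i$. Let $N_{\mathcal C}(P_1,\dots,P_k)$ count the $x\in\mathcal C$ in the box $|x_j|\leq P_j$ $(1\leq j\leq k)$. Apply Lemma \ref{Lattice} (1) to $\Lambda_z$ for each $z=\hat x_i$ outside $D(\Q)$. For $T\geq1$ we get the \emph{shrinking inequality}
\begin{equation}\label{Shrink}
N_{\mathcal C}(P_1,\dots,P_k)\leq(5T)^rN_{\mathcal C}(P_1,\dots,P_i/T,\dots,P_k)+\#\{x\in\mathcal C\cap\Sigma_i(\Q):|x_j|\leq P_j\ \forall j\}.
\end{equation}
We drop the subscript when $\mathcal C=Y(\Z)$. By Lemma \ref{Dim} and the trivial bound, for $P\geq1$
\begin{equation}\label{DegCount}
\#(\mathcal S(P)\cap\Sigma_i(\Q))\ll P^{kr-1}.
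\end{equation}

\begin{lemma}\label{Weak}
For $P\geq1$ and $\epsilon>0$ we have $N(P)\ll_\epsilon P^{kr+\epsilon}$.
\end{lemma}
\begin{proof}
Use (\ref{Shrink}) for $i=1,\dots,k$ in turn, together with (\ref{DegCount}). This gives
$$N(P)\leq(5T)^{kr}N(P/T)+O_T(P^{kr-1}).$$
Thus $u_h:=T^{-hkr}N(T^h)$ satisfies $u_h\leq5^{kr}u_{h-1}+O_T(1)$, whence $u_h\ll_T5^{krh}$. Choose $T$ with $T^\epsilon\geq5^{kr}$, and use the monotonicity of $N$.
\end{proof}

\begin{lemma}\label{Round}
Let $P\geq1$.
\begin{itemize}
\item[(1)] We have $\sum_zE_P(\Lambda_z)\ll P^{kr-2\delta}$, where $z$ runs over the integral $(k-1)$-tuples outside $D(\Q)$ whose vectors have length at most $P$.
\item[(2)] For each $i$, all but $O(P^{kr-\delta})$ of the $x\in\mathcal S(P)$ are such that $\hat x_i\notin D(\Q)$ and $\Lambda_{\hat x_i}$ is round.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Take $T=P^{1/(2kr)}$. By Lemma \ref{Lattice} (2), the sum is $\ll T^{r-1}N(P,\dots,P,P/T)$. Now shrink the first $k-1$ vectors by (\ref{Shrink}) and (\ref{DegCount}), and apply Lemma \ref{Weak}. The sum is then
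$$\ll T^{kr-1}\big(N(P/T)+P^{kr-1}\big)\ll_\epsilon T^{-1}P^{kr+\epsilon}+P^{kr-1/2}.$$
This suffices, because $2\delta<1/(2kr)$.

(2) If $\Lambda_z$ is not round, then $\#\Lambda_z(P)\ll P^\delta E_P(\Lambda_z)$ by (\ref{Mink}). We conclude by (1) and (\ref{DegCount}).
\end{proof}

\subsection{Degenerate Term}

\begin{definition}
Let $V\subset\Aff^{ln}$ be a multicone with equations $f_j$, and let $Q\geq1$ be an integer. A point $z\in\Z^{ln}$ is \emph{$Q$-far from $V$} (at the scale $P$) if
$$\max_j|f_j(z/P)|\geq1/Q\qquad\text{and}\qquad\max_j|f_j(z)|_p\geq|Q!|_p\quad\text{for every prime }p.$$
\end{definition}

\begin{lemma}\label{Far}
Let $0\leq l\leq k$, and let $V\subset\Aff^{ln}$ be a multicone with $\codim V>l(R+1)$. For every $\epsilon>0$ there is $Q$ such that, for all large $P$,
$$\#\{x\in\mathcal S(P):(x_1,\dots,x_l)\text{ is not $Q$-far from }V\}\leq\epsilon N(P)+O(P^{kr-\delta}).$$
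\end{lemma}
\begin{proof}
We argue by induction on $l$. If $l=0$, the $f_j$ are integers, not all zero, and the set is empty for $Q\geq\max_j|f_j|$.

Let $l\geq1$ and $V':=V^{(R+1)}$. By (\ref{Jump}), $\codim V'>(l-1)(R+1)$. Let $Q'$ be given by the induction hypothesis for $V'$ and $\epsilon/2$. By that hypothesis and Lemma \ref{Round} (2), we may restrict to those $x$ for which $z:=(x_1,\dots,x_{l-1})$ is $Q'$-far from $V'$, $\hat x_l\notin D(\Q)$, and $\Lambda:=\Lambda_{\hat x_l}$ is round.

Fix such an $\hat x_l$. Then $z$ is fixed, and $y:=x_l$ runs over all of $\Lambda(P)$. The numbers $\#\Lambda(P)$ sum to at most $N(P)$ as $\hat x_l$ varies. So it suffices to find $Q$, independent of $\hat x_l$ and of large $P$, such that $(z,y)$ is $Q$-far from $V$ for all but a proportion $\epsilon/2$ of the $y\in\Lambda(P)$.

As $z$ is $Q'$-far from $V'$, we have $z\bmod p\notin V'(\F_p)$ for all $p>Q'$. By Lemma \ref{Sieve} we can choose $Q_1\geq Q'$ so that, for large $P$ and outside a proportion $\epsilon/4$ of the $y$,
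$$\max_j|f_j(z,y)|_p=1\qquad\text{for all }p>Q_1.$$
Moreover, $z/P$ lies in a compact set disjoint from $V'(\R)$, and for each $p$ the point $z$ lies in a compact subset of $\Z_p^{(l-1)n}$ disjoint from $V'(\Q_p)$. These compact sets depend only on $V'$ and $Q'$. Apply Lemma \ref{OnePlace} at $v=\infty$ and at each $p\leq Q_1$, with $\epsilon/(4Q_1)$ in place of $\epsilon$. It gives numbers $\eta_v>0$ such that, outside a further proportion $\epsilon/4$ of the $y$,
$$\max_j|f_j(z/P,y/P)|>\eta_\infty,\qquad\max_j|f_j(z,y)|_p>\eta_p\quad(p\leq Q_1).$$
Any $Q$ with $1/Q\leq\eta_\infty$ and $|Q!|_p\leq\eta_p$ for all $p\leq Q_1$ has the required property.
\end{proof}

By Lemma \ref{Dim}, we may apply Lemma \ref{Far} with $l=k-1$ and $V=D$.

\subsection{Main Term}\label{MainTerm}

\begin{proof}[Proof of Proposition \ref{Cube} (1)]
Apply Lemma \ref{Far} to $D$ with $\epsilon=1/2$. The minors of $J$ have total degree $(k-1)R$. So if $z$ is $Q$-far from $D$, then (\ref{Det}) gives
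$$\det\Lambda_z\geq\frac{P^{(k-1)R}}{Q\cdot Q!}.$$
There are $O(P^{(k-1)n})$ tuples $z$ to consider. By Lemma \ref{Lattice} (2) and Lemma \ref{Round} (1), for large $P$
$$N(P)\leq\tfrac12N(P)+O\big(P^{(k-1)n+r-(k-1)R}\big)+O(P^{kr-\delta}).$$
The middle exponent equals $kr$, so $N(P)\ll P^{kr}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cube} (2)]
Consider first a product $\Phi=\prod_v\Phi_v$ of non-negative functions of the following kind. The function $\Phi_\infty$ is Lipschitz on $\R^{kn}$ with compact support. Each $\Phi_p$ is locally constant and supported in $\Z_p^{kn}$, and it is the indicator function of $\Z_p^{kn}$ for $p$ outside a finite set $S_0$. Since $\mu_\infty$ is homogeneous of degree $kr$, we may rescale $P$ and assume that $\Phi_\infty$ is supported in $|x_1|,\dots,|x_k|\leq1$.

Let $I_v$ be as in (\ref{OverZ}). It is continuous off $D(\Q_v)$. For $p\notin S_0$ and $z\in\Z_p^{(k-1)n}\setminus D(\Q_p)$ we have
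\begin{equation}\label{AtLeastOne}
I_p(z)=\Delta_p(z)^{-1}\geq1,\qquad\text{and hence}\qquad\mu_p(\Phi_p)\geq1.
\end{equation}

On integral tuples, $\prod_p\Phi_p$ is periodic modulo some $q$. Fix an integral $z\notin D(\Q)$, and apply Lemma \ref{Lattice} (3) to each class of $\Lambda_z/q\Lambda_z$. Using $\Lambda_z\otimes\Z_p=\ker J(z)\cap\Z_p^n$ and (\ref{Det}), we get
$$\sum_{y\in\Lambda_z}\Phi_\infty\Big(\frac zP,\frac yP\Big)\prod_p\Phi_p(z,y)=P^{r-(k-1)R}\,I_\infty(z/P)\prod_pI_p(z)+O(E_P(\Lambda_z)).$$
Let $\mathcal Z$ be any set of integral $(k-1)$-tuples outside $D(\Q)$. By Lemma \ref{Round} (1), the terms with $\hat x_k\in\mathcal Z$ contribute to $\nu_P(\Phi)$ the amount
\begin{equation}\label{FibreSum}
P^{-(k-1)n}\sum_{z\in\mathcal Z}I_\infty(z/P)\prod_pI_p(z)+O(P^{-2\delta}).
\end{equation}

Now let $S\supset S_0$ be a finite set of primes. For $v\in S\cup\{\infty\}$, let $0\leq\chi_v\leq1$ be a continuous function on $\Q_v^{(k-1)n}$ with compact support disjoint from $D(\Q_v)$. Then $\chi_vI_v$ is continuous with compact support. The equidistribution of integers in residue classes gives
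\begin{equation}\label{Riemann}
P^{-(k-1)n}\sum_z(\chi_\infty I_\infty)(z/P)\prod_{p\in S}(\chi_pI_p)(z)\longrightarrow\prod_{v\in S\cup\{\infty\}}\int\chi_vI_v.
\end{equation}

\emph{Lower bound.} Take for $\mathcal Z$ all integral tuples outside $D(\Q)$. By (\ref{AtLeastOne}), the sum in (\ref{FibreSum}) is at least the sum in (\ref{Riemann}). Let each $\chi_v$ increase to $1$ off $D(\Q_v)$. By (\ref{OverZ}),
$$\liminf_{P\to\infty}\nu_P(\Phi)\geq\prod_{v\in S\cup\{\infty\}}\mu_v(\Phi_v)\qquad\text{for every finite }S\supset S_0.$$
Apply this first with $S_0=\emptyset$ and $\Phi_\infty(0)>0$. Then $\mu_\infty(\Phi_\infty)>0$ by (\ref{OverZ}), while the left side is finite by part (1). It follows that $\mu_\infty$ is finite on bounded sets and that $\prod_p\mu_p(\Z_p^{kn})$ converges. So $\mu$ is a Radon measure. Returning to our general $\Phi$ and letting $S$ grow, we get $\liminf\nu_P(\Phi)\geq\mu(\Phi)$.

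\emph{Upper bound.} Let $\epsilon>0$, and take $Q$ from Lemma \ref{Far} for $D$. By part (1), the terms for which $\hat x_k$ is not $Q$-far from $D$ contribute $O(\epsilon+P^{-\delta})$ to $\nu_P(\Phi)$.

Let $\mathcal Z$ be the set of $Q$-far tuples whose vectors have length at most $P$, and let $S:=S_0\cup\{p\leq Q\}$. For $z\in\mathcal Z$ we have $I_p(z)=1$ for all $p\notin S$. We can also choose the $\chi_v$, independently of $P$, so that $\chi_\infty(z/P)=\chi_p(z)=1$ for all $z\in\mathcal Z$ and $p\in S$. The sum in (\ref{FibreSum}) is then at most the sum in (\ref{Riemann}). The limit of the latter is at most $\mu(\Phi)$, by (\ref{OverZ}) and (\ref{AtLeastOne}). Thus $\limsup\nu_P(\Phi)\leq\mu(\Phi)+O(\epsilon)$.

We have shown that $\nu_P(\Phi)\to\mu(\Phi)$ for the products considered. Every element of $C_c(\mathcal Y)$ is a uniform limit of linear combinations of such products, supported in a fixed compact set. With part (1), this proves the assertion.
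\end{proof}

\subsection{Contribution of the Cusp}\label{CuspSec}

Fix $T:=5^{2kr}$. A \emph{shape} is a tuple $\mathbf P=(P_1,\dots,P_k)$ of powers of $T$ with $1\leq P_1\leq\dots\leq P_k$. Its \emph{box} is the set of $x$ with $|x_j|\leq P_j$ for all $j$. We put
$$\rho_0:=P_1,\qquad\rho_l:=\frac{P_{l+1}}{P_l}\quad(1\leq l\leq k-1),\qquad\Pi(\mathbf P):=\prod_{j=1}^kP_j,\qquad G(\mathbf P):=\prod_{l=1}^{k-1}\rho_l^{\,l(k-l)-1}.$$
For $0\leq l_0\leq k-1$, call $x$ \emph{$l_0$-good} if $(x_1,\dots,x_l)\notin\mathcal B_l$ for all $1\leq l\leq l_0$. This is a condition on $x_1,\dots,x_{l_0}$ only.

\begin{lemma}\label{SkewDeg}
Let $0\leq l_0<i\leq k$, and let $\mathbf P$ be a shape with $P_{l_0+1}=\dots=P_k$. The number of $l_0$-good integral points of $\Sigma_i$ in the box of $\mathbf P$ is $\ll\Pi(\mathbf P)^rG(\mathbf P)$.
\end{lemma}
\begin{proof}
To each $x\in\Sigma_i(\Q)$ we attach a \emph{type} $\mathbf a$ by descending induction. Suppose that $a_{l+1},\dots,a_k$, and hence $V_l$, are defined and that $(x_1,\dots,x_l)\in V_l$. Let $n-a_l$ be the dimension of the fibre of $V_l$ over $(x_1,\dots,x_{l-1})$. Then $(x_1,\dots,x_{l-1})\in V_l^{(a_l)}=V_{l-1}$, and we can continue.

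There are $O(1)$ types. To count the points of a given type, choose $x_1,x_2,\dots,x_k$ in turn, each in a fibre of dimension $n-a_l$. By the trivial bound their number is
$$\ll\prod_{j=1}^kP_j^{\,n-a_j}=\Pi(\mathbf P)^r\prod_{l=0}^{k-1}\rho_l^{\,e_l},\qquad e_l:=(k-l)R-(a_{l+1}+\dots+a_k).$$
By (\ref{Strata}) we have $e_l\leq\codim V_l-lR-1$.

Now suppose that $\mathbf a$ is the type of an $l_0$-good point. Then $V_0(\Q)$ is non-empty, so $e_0\leq-1$. For $1\leq l\leq l_0$, the set $V_l(\Q)$ is not contained in $\mathcal B_l$. As $i>l$, this forces $\codim V_l\leq l(k-l)+R$, and so $e_l\leq l(k-l)-1$. For $l>l_0$ we have $\rho_l=1$. The lemma follows.
\end{proof}

\begin{lemma}\label{Skew}
For any shape $\mathbf P$, the number of $(k-1)$-good points of $Y(\Z)$ in the box of $\mathbf P$ is
$$\ll\Pi(\mathbf P)^r\,G(\mathbf P)\,(P_k/P_1)^{1/2}.$$
\end{lemma}
\begin{proof}
Write $P_j=T^{m_j}$. For $m_1\leq h\leq m_k$, let $\mathbf P^h$ be the shape with entries $\min(P_j,T^h)$, and let $l(h):=\#\{j:m_j<h\}$, so that $l(h)\leq k-1$. The ratios of consecutive entries of $\mathbf P^h$ are at most those of $\mathbf P$. Hence $G(\mathbf P^h)\leq G(\mathbf P)$. Let $u_h\,\Pi(\mathbf P^h)^r$ be the number of $l(h)$-good points of $Y(\Z)$ in the box of $\mathbf P^h$.

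Let $h>m_1$. We pass from $\mathbf P^h$ to $\mathbf P^{h-1}$ by dividing by $T$ the entries of index $i>l(h)$. Being $l(h)$-good does not involve these vectors, so we may apply (\ref{Shrink}) to each of them in turn. Every intermediate box is contained in the box of $\mathbf P^h$, so Lemma \ref{SkewDeg} bounds the degenerate terms. An $l(h)$-good point is also $l(h-1)$-good. As $T$ is fixed, we obtain
$$u_h\leq5^{kr}u_{h-1}+O(G(\mathbf P)).$$
The box of $\mathbf P^{m_1}$ is a cube, so $u_{m_1}\ll1\leq G(\mathbf P)$ by Proposition \ref{Cube} (1). Therefore
$$u_{m_k}\ll5^{kr(m_k-m_1)}G(\mathbf P)=(P_k/P_1)^{1/2}G(\mathbf P).$$
This proves the lemma, since a $(k-1)$-good point is $l(m_k)$-good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cusp}]
Let $\Gamma$ be one of the lattices to be counted. Take a reduced basis $v_1,\dots,v_k$, so that $|v_j|\leq C\lambda_j$ with $C\geq1$ depending only on $n$. Let $P_j$ be the least power of $T$ with $P_j\geq kC\lambda_j$. This attaches to $\Gamma$ a shape with $\Pi(\mathbf P)\ll B$ and $P_k/P_1\gg K$.

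For integers $|t_{ij}|\leq\lambda_j/\lambda_i$, the vectors
$$x_j:=v_j+\sum_{i<j}t_{ij}v_i\qquad(1\leq j\leq k)$$
form a basis of $\Gamma$ in the box of $\mathbf P$. Each such basis is a point of $Y(\Z)$, and it is $(k-1)$-good because $\Gamma\otimes\Q\notin Z$. The number of these bases is at least
$$\prod_{i<j}\frac{\lambda_j}{\lambda_i}\gg\prod_{l=1}^{k-1}\rho_l^{\,l(k-l)}=G(\mathbf P)\,\frac{P_k}{P_1}.$$
By Lemma \ref{Skew}, the number of our lattices with shape $\mathbf P$ is therefore
$$\ll\Pi(\mathbf P)^r(P_k/P_1)^{-1/2}\ll K^{-1/4}\,\Pi(\mathbf P)^r\prod_{l=1}^{k-1}\rho_l^{-1/4}.$$
For fixed $\rho_1,\dots,\rho_{k-1}$, the sum of $\Pi(\mathbf P)^r$ over the possible $P_1$ is a geometric sum of size $O(B^r)$. Each $\rho_l$ runs over powers of $T$, so the remaining sums converge.
\end{proof}

This completes the proof of Theorem \ref{MainThm}.

\section{Complements}

\subsection{Accumulating Subvarieties}

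\begin{proposition}\label{Accum}
Under the hypotheses of Theorem \ref{MainThm}, let $k=2$ and let $n$ be odd. Then the conclusion of the theorem fails for $U=X$ and $\varphi=1$.
\end{proposition}
\begin{proof}
As $n$ is odd, the kernel of $\omega_1$ contains a non-zero $x\in\Z^n$. The space $\ker J(x)$ has dimension at least $r+1$ and contains $x$. So the planes $\langle x,y\rangle$ with $y\in\ker J(x)$ form a linear subspace of $X$ of dimension at least $r-1$. It carries $\gg B^r$ rational points of height at most $B$.

This subspace has dimension at most $n-2<\dim X$. The theorem applies to an open set disjoint from it, and that open set already accounts for the whole predicted main term.
\end{proof}

\subsection{The Range of the Hardy--Littlewood Formula}\label{Limit}

Every tuple with $x_1=0$ lies on $Y$, and $\mathcal S(P)$ contains $\gg P^{(k-1)n}$ such tuples. They lie in a closed set of Leray measure zero. If $n\leq kR$, then $(k-1)n\geq k(n-R)$, so Proposition \ref{Cube} (2) cannot hold. To prove Manin's conjecture in that range by counting bases, one would have to separate the dependent tuples from the others.

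\begin{thebibliography}{99}

\bibitem{BM90} V.~V. Batyrev and Yu.~I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

\bibitem{Bi62} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.

\bibitem{BB18} V. Blomer and J. Br\"udern, \emph{Counting in hyperbolic spikes: the diophantine analysis of multihomogeneous diagonal equations}, J. Reine Angew. Math. 737 (2018), 255--300.

\bibitem{Br02} R. de la Bret\`eche, \emph{Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e 5}, Duke Math. J. 113 (2002), 421--464.

\bibitem{BH21} T.~D. Browning and D.~R. Heath-Brown, \emph{The geometric sieve for quadrics}, Forum Math. 33 (2021), 147--165.

\bibitem{Ca59} J.~W.~S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{CT02} A. Chambert-Loir and Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002), 421--452.

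\bibitem{DW26} Y. Diao and L. Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.

\bibitem{Ek91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem{FMT89} J. Franke, Yu.~I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem{Ho23} L. Hochfilzer, \emph{Systems of bihomogeneous forms of small bidegree}, preprint, 2023.

\bibitem{Pe95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

\bibitem{Po03} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003), 353--373.

\bibitem{RM18} S.~L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.

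\bibitem{Sc16} D. Schindler, \emph{Manin's conjecture for certain biprojective hypersurfaces}, J. Reine Angew. Math. 714 (2016), 209--250.

\bibitem{Sc68} W.~M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem{Si45} C.~L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\end{thebibliography}

\end{document}
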